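\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}{\mathbf{1}}
\newcommand{\DG}{\mathrm{DG}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{\bf Kinetic De Giorgi classes and the Harnack inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study functions of time, position and velocity that satisfy the local
energy inequalities of kinetic Fokker-Planck equations but are not assumed to
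solve any equation. For every growth exponent $p>1$, we prove local
boundedness, H\"older continuity, and the weak and full Harnack inequalities.
This extends to the kinetic setting the theorems of E.~De~Giorgi (1957),
E.~DiBenedetto and N.~S.~Trudinger (1984), and U.~Gianazza and V.~Vespri
(2006). The main step is to extract regularity in the position variable from
the energy inequalities alone. The same proof gives the Harnack inequality for
the kinetic Trudinger equation with rough coefficients. The definition of the
classes is sharp: if the initial energy is multiplied by any constant larger
than $1$, all the conclusions fail.
\end{abstract}

\section{Introduction}

We consider functions $u(t,x,v)$, defined in an open subset of
$\R\times\R^d\times\R^d$, about which nothing is known except a family of
energy inequalities. Fix $p\in(1,\infty)$. For $z_0=(t_0,x_0,v_0)$ and $r>0$,
the kinetic cylinder $Q_r(z_0)$ and its time slices are
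\begin{align*}
 D_r^t=D_r^t(z_0)&=B_{r^{p+1}}\big(x_0+(t-t_0)v_0\big)\times B_r(v_0)
 \qquad (t\in\R),\\
 Q_r(z_0)&=\{(t,x,v):\ t_0-r^p<t<t_0,\ (x,v)\in D_r^t(z_0)\}.
\end{align*}
The inequalities in question are
\begin{equation}\label{e:dg}
\begin{split}
 \int_{D_r^t}(u-k)_\pm^p
 &+\frac1\gamma\int_s^t\!\!\int_{D_r^\tau}|\nabla_v(u-k)_\pm|^p\\
 &\le \int_{D_R^s}(u-k)_\pm^p
 +\frac{\gamma}{(R-r)^p}\int_s^t\!\!\int_{D_R^\tau}(u-k)_\pm^p ,
\end{split}
\end{equation}
where $(u-k)_\pm=\max(\pm(u-k),0)$ and a function integrated over $D_r^t$ is
evaluated at time $t$. For $p=2$, they are satisfied by weak solutions of the
kinetic Fokker-Planck equation
\begin{equation}\label{e:kfp}
 (\partial_t+v\cdot\nabla_x)u=\nabla_v\cdot(A\nabla_vu)
\end{equation}
with $A$ measurable, bounded and uniformly elliptic.

In the elliptic and parabolic theories, the energy inequalities contain all
the information needed for H\"older continuity and for the Harnack inequality.
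As far as we know, it has remained open whether this is true in the kinetic
case, even for local boundedness and even for $p=2$. The difficulty is that
\eqref{e:dg} involves no derivative in $x$ and gives no expression for
$(\partial_t+v\cdot\nabla_x)u$. We answer this question here.

\subsection{Main results}

\begin{definition}[Kinetic De Giorgi classes]\label{d:dg}
Let $\Omega\subset\R^{1+2d}$ be open and $\gamma\ge1$. A function $u$ belongs
to $\DG_p^\pm(\Omega,\gamma)$ if $u,\nabla_vu\in L^p_{\mathrm{loc}}(\Omega)$
and, for all $k\in\R$, $Q_R(z_0)\Subset\Omega$ and $r\in(0,R)$, inequality
\eqref{e:dg} holds with the corresponding sign for almost every $(s,t)$ such
that $t_0-R^p<s<t<t_0$.
\end{definition}

The results are stated in a \emph{cylindrical domain}
$\Omega=I\times B^x\times B^v$, where $I$ is a bounded open interval and
$B^x,B^v$ are open balls. For two points of $\Omega$ we write
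\[
 (t,x,v)\prec(t',x',v')\qquad\text{if}\qquad t<t'\quad\text{and}\quad
 \frac{x'-x}{t'-t}\in B^v .
\]
A pair $(U_-,U_+)$ of non-empty open sets $U_\pm\Subset\Omega$ is
\emph{admissible} if $z\prec z'$ for all $z\in\overline{U_-}$ and
$z'\in\overline{U_+}$.

\begin{theorem}[Regularity in kinetic De Giorgi classes]\label{t:main}
There exist $q_0>0$ and $\alpha\in(0,1)$, depending only on $d,p,\gamma$, with
the following property. Let $\Omega$ be a cylindrical domain, let
$U\Subset U'\Subset\Omega$ be open, and let $(U_-,U_+)$ be admissible.
\begin{enumerate}
\item[\rm(i)] If $u\in\DG_p^+(\Omega,\gamma)$ and $q>0$, then
 $\sup_Uu_+\le C\|u_+\|_{L^q(U')}$.
\item[\rm(ii)] If $u\in\DG_p^-(\Omega,\gamma)$ is non-negative, then
 \[ \Big(\int_{U_-}u^{q_0}\Big)^{1/q_0}\le C\inf_{U_+}u . \]
\item[\rm(iii)] If $u$ is non-negative and belongs to both classes, then
 $\sup_{U_-}u\le C\inf_{U_+}u$.
\item[\rm(iv)] If $u$ belongs to both classes, then it has a continuous
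 representative, and $\|u\|_{C^\alpha(\overline U)}\le C\|u\|_{L^p(U')}$.
\end{enumerate}
The constants $C$ depend only on $d,p,\gamma$, on the sets involved and, in
{\rm(i)}, on $q$.
\end{theorem}

\begin{remark}
The classes are invariant under Galilean translations and kinetic dilations.
The estimates therefore hold around every point and at every scale.
\end{remark}

\begin{remark}
The restriction on $(x'-x)/(t'-t)$ is necessary in (ii), up to replacing $B^v$
with its closure. Indeed, if $|e|=1$ and $c=\sup_{v\in B^v}v\cdot e$, then
$\un_{\{x\cdot e-ct<b\}}$ is independent of $v$ and non-decreasing along free
transport, so that it belongs to $\DG_p^-$.
\end{remark}

Since no linear structure is used, the proof also applies to a nonlinear
equation. The \emph{kinetic Trudinger equation} is
\begin{equation}\label{e:trud}
 (\partial_t+v\cdot\nabla_x)\,u^{p-1}
 =\nabla_v\cdot\mathcal A(t,x,v,u,\nabla_vu),
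\end{equation}
where the Carath\'eodory function $\mathcal A$ satisfies, for some
$0<\lambda\le\Lambda$,
\begin{equation}\label{e:structure}
 \mathcal A(t,x,v,u,\xi)\cdot\xi\ge\lambda|\xi|^p,\qquad
 |\mathcal A(t,x,v,u,\xi)|\le\Lambda|\xi|^{p-1}.
\end{equation}
A function $u\ge0$ is a \emph{weak sub-solution} (resp.\ \emph{super-solution})
if $u,\nabla_vu\in L^p_{\mathrm{loc}}$ and \eqref{e:trud} holds with $\le$
(resp.\ $\ge$) in the sense of distributions. When $p<2$ we also require
$\nabla_v(u^{p-1})\in L^p_{\mathrm{loc}}$; see Remark~\ref{r:psmall}. A
\emph{weak solution} is both a sub-solution and a super-solution.

\begin{theorem}[Harnack inequality for the kinetic Trudinger equation]
\label{t:trud}
Let $1<p<\infty$ and assume \eqref{e:structure}. Conclusions {\rm(i)},
{\rm(ii)} and {\rm(iii)} of Theorem~\ref{t:main} hold respectively for
non-negative weak sub-solutions, super-solutions and solutions of
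\eqref{e:trud} in $\Omega$. The constants depend on $\lambda,\Lambda$ instead
of $\gamma$.
\end{theorem}

\begin{remark}
For $p\ne2$, constants cannot be subtracted from solutions of \eqref{e:trud}.
We make no claim about the continuity of these solutions.
\end{remark}

The first term in the right hand side of \eqref{e:dg} has coefficient exactly
$1$. Our last result shows that this cannot be relaxed.

\begin{theorem}[Sharpness]\label{t:sharp}
For every $K>1$ there exist non-negative functions
$u_1,u_2\in L^p_{\mathrm{loc}}$, depending only on $x$, which satisfy
\begin{equation}\label{e:slices}
 \int_{D_R^t}(u-k)_\pm^p\le K\int_{D_R^s}(u-k)_\pm^p
\end{equation}
for all $k\in\R$, all $Q_R(z_0)\subset\R^{1+d}\times B_1$ and all
$s,t\in[t_0-R^p,t_0]$, and such that in every non-empty open set:
\begin{itemize}
\item $u_1$ does not belong to $L^q$ for any $q>p$;
\item $u_2$ takes each of the values $0$ and $1$ on a set of positive measure.
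\end{itemize}
\end{theorem}

\begin{remark}\label{r:sup}
Since $\nabla_vu_i=0$, both functions satisfy \eqref{e:dg} with the initial
energy multiplied by $K$. Averaging \eqref{e:slices} in $s$ shows that they
also satisfy the energy estimate in its familiar form
\[
 \sup_{t_0-r^p<t<t_0}\int_{D_r^t}(u-k)_\pm^p
 +\int_{Q_r(z_0)}|\nabla_v(u-k)_\pm|^p
 \le\frac{K}{(R-r)^p}\int_{Q_R(z_0)}(u-k)_\pm^p .
\]
The parabolic analogue of this estimate implies local boundedness \cite{lsu}.
In the kinetic case it gives no gain of integrability at all.
\end{remark}

\subsection{Background and earlier work}

\paragraph{Elliptic and parabolic De Giorgi classes.}
E.~De~Giorgi \cite{dg} proved H\"older continuity for all functions whose
truncations satisfy the Caccioppoli inequality. E.~DiBenedetto and
N.~S.~Trudinger \cite{dt} showed that the same information yields the weak and
full Harnack inequalities. Parabolic classes were introduced by
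O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva \cite{lsu}. The
Harnack inequality in these classes is due to G.~L.~Wang \cite{wang}, and to
U.~Gianazza and V.~Vespri \cite{gv} for homogeneous classes of order $p$.
Definition~\ref{d:dg} is the direct transcription of the parabolic one, see for
instance \cite{guerand}, with kinetic cylinders and without lower order terms.

\paragraph{Kinetic equations with rough coefficients.}
For \eqref{e:kfp}, local boundedness was proved by A.~Pascucci and S.~Polidoro
\cite{pp}, H\"older continuity by W.~Wang and L.~Zhang \cite{wz}, the Harnack
inequality by F.~Golse, C.~Imbert, C.~Mouhot and A.~F.~Vasseur \cite{gimv}, and
the weak Harnack inequality by J.~Guerand and C.~Imbert \cite{gi}. Other proofs
and extensions are given in \cite{gm,nz,dh,dmnz}. All these works return to the
equation after the energy estimate. They use a differential identity or
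inequality for $(\partial_t+v\cdot\nabla_x)u$, together with a fundamental
solution, a hypoelliptic estimate or an integration along trajectories. Classes
denoted by $\mathrm{kDG}^\pm$ appear in C.~Imbert's monograph \cite{imbert}. To
our understanding, the hypoelliptic information is there derived from the
equation and then built into the classes, rather than deduced from
\eqref{e:dg}.

\paragraph{Nonlinear diffusions.}
Without the variable $x$, the Harnack inequality for \eqref{e:trud} is due to
N.~S.~Trudinger \cite{trudinger}; see also \cite{kk}. P.~Garain and
K.~Nystr\"om \cite{gn} treated nonlinear kinetic equations with $p=2$ and asked
for a theory with $p\ne2$. H.~Dietert, L.~Niebel and R.~Zacher \cite{dnz}
recently obtained a gain of integrability and local boundedness for kinetic
equations with $p$-growth. The question in \cite{gn} and the results of
\cite{dnz} concern the equation with $u$ in place of $u^{p-1}$. That equation
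is not homogeneous and is not considered here. We are not aware of an earlier
Harnack inequality for \eqref{e:trud} with $p\neq2$.

\subsection{Expansion of positivity}

S.~N.~Kruzhkov \cite{kruzhkov} observed that positivity can be expanded by
combining a Poincar\'e inequality for the truncated logarithm of a
super-solution with the local upper bound. This method was applied to kinetic
equations in \cite{wz,gi}. We use it as in \cite{gi}, through the fact that the
energy of the truncated logarithm grows only linearly with the height of the
truncation. The kinetic Poincar\'e inequality of \cite{gi} requires control of
the transport derivative, so we apply the classical one, in $v$ only.
Positivity is then carried forward in $(t,x)$ by a sliding ball argument of the
kind used for strong maximum principles \cite{bony}.

To pass from a set of small measure to a pointwise bound, we use local
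clustering, in the spirit of \cite{dgv}. Our clustering estimate is polynomial
in the measure of the set, so the Ink-spots theorem of \cite{is} is not needed.
A Harnack inequality for De Giorgi classes without a covering argument goes
back to \cite{dibenedetto}.

\subsection{A pseudo-Poincar\'e inequality}

Both the local upper bound and the clustering estimate rest on the following
inequality, which compares a function with its averages over small cylinders.
We write $Q_r=Q_r(0)$.

\begin{theorem}[Pseudo-Poincar\'e inequality]\label{t:pp}
Let $a\in(0,1]$, $\frac12\le r<R\le1$ and $M>0$. Let $g,W\ge0$ vanish outside
$Q_R$, with $\|g\|_{L^1}+\|W\|_{L^1}\le M$. Assume that for all
$\sigma\in\R^d$,
\begin{equation}\label{e:hyp-v}
 \int_{Q_R\cap\{|v+\sigma|<R\}}|g(t,x,v+\sigma)-g(t,x,v)|\le M|\sigma|^a .
\end{equation}
Assume also that for all $Q_{\rho'}(z_0)\Subset Q_R$, all $\rho\in(0,\rho')$
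and almost every $s<t$ in $(t_0-(\rho')^p,t_0)$,
\begin{equation}\label{e:hyp-t}
 \int_{D_\rho^t}g\le\int_{D_{\rho'}^s}g
 +\frac1{(\rho'-\rho)^p}\int_s^t\!\!\int_{D_{\rho'}^\tau}W .
\end{equation}
Then, with $\beta=\frac{a}{2(p+1)^2}$ and $C=C(d,p,a)$, we have for all
$\rho\in(0,1]$,
\[
 \int_{Q_r}\Big|g(z)-\frac1{|Q_\rho|}\int_{Q_\rho(z)}g\Big|\dd z
 \le\frac{CM}{R-r}\,\rho^\beta .
\]
\end{theorem}

The idea is to use \eqref{e:hyp-t} over the time $\tau=\rho^{p+1/2}$, which is
much shorter than the natural time $\rho^p$. We may then take $\rho'$ very close
to $\rho$, and we find that the averages of $g$ at scale $\rho$ almost decrease
along free transport. Since transport preserves integrals, they are almost
invariant. A change of velocity of size $\rho^{1/2}$ is still small, but in time
$\tau$ it produces a displacement $\rho^{p+1}$, the full width of a slice.
H\"ormander's commutation of flows \cite{hormander}, see also \cite{aamn}, then
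compares the averages at scales $\rho$ and $\rho/2$, with errors that are
summable over dyadic scales.

\paragraph{Galilean translations and dilations.}
We use the group law and the dilations
\[
 (t,x,v)\circ(s,h,\sigma)=(t+s,\,x+h+sv,\,v+\sigma),\qquad
 S_r(t,x,v)=(r^pt,r^{p+1}x,rv).
\]
Left and right translations preserve Lebesgue measure, and
$Q_r(z_0)=z_0\circ S_r(Q_1)$. In particular $|Q_r(z_0)|=r^n|Q_1|$ with
$n=p+(p+2)d$. We also set
\[
 Y_\tau z=(t+\tau,x+\tau v,v),\qquad X_hz=(t,x+h,v),\qquad
 V_\sigma z=(t,x,v+\sigma).
\]
Our cylinders are open. Every point $z$ lies in $Q_r(Y_\tau z)$ when
$0<\tau<r^p$.

\paragraph{Organization of the article.}
Section~\ref{s:classes} introduces energy classes that contain both the De
Giorgi classes and the solutions of \eqref{e:trud}. Theorem~\ref{t:pp} is proved
in Section~\ref{s:pp}, the local upper bound in Section~\ref{s:upper}, and the
Harnack inequalities in Section~\ref{s:harnack}. Section~\ref{s:sharp} contains
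the counterexample. The energy inequality for \eqref{e:trud} is derived in
Appendix~\ref{a:energy} and the H\"older estimate in Appendix~\ref{a:holder}.

\paragraph{Notation.}
Points of $\R^{1+2d}$ are written $z=(t,x,v)$, and
$\T=\partial_t+v\cdot\nabla_x$. Suprema and infima of measurable functions are
essential ones, and pointwise inequalities hold almost everywhere. A constant is
\emph{universal} if it depends only on $d,p,\gamma$. The symbol $\lesssim$
denotes an inequality up to a universal factor; in Section~\ref{s:pp} this
factor depends only on $d,p,a$.

\section{Energy classes and log-transform}\label{s:classes}

\subsection{Energy classes}

Outside Section~\ref{s:pp}, we fix $a=\min(1,p-1)$ and let $\beta$ be the
corresponding exponent in Theorem~\ref{t:pp}. Given $u\ge0$, a level $k>0$ and
a sign, we set
\begin{equation}\label{e:w}
 w=\Big(\frac uk-1\Big)_\pm,\qquad W=(1+w)^p\,\un_{\{w>0\}} .
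\end{equation}
The function $w$ takes values in $J_+=[0,\infty)$ or in $J_-=[0,1]$, according
to the sign.

\begin{definition}[Energy classes]\label{d:energy}
A function $u\ge0$ with $u,\nabla_vu\in L^p_{\mathrm{loc}}(\Omega)$ belongs to
$\E^\pm(\Omega,\gamma)$ if there is $\Phi\colon J_\pm\to[0,\infty)$ with
$\Phi(0)=0$ and
\begin{align}
 \Phi(\xi)&\ge\gamma^{-1}\min(\xi,1)^{p+2}(1+\xi)^p,\label{e:phi1}\\
 |\Phi(\xi)-\Phi(\xi')|&\le\gamma(1+\xi+\xi')^{p-a}|\xi-\xi'|^a,\label{e:phi2}
\end{align}
such that, for all $k>0$, $Q_R(z_0)\Subset\Omega$, $r\in(0,R)$ and almost every
$s<t$ in $(t_0-R^p,t_0)$,
\begin{equation}\label{e:energy}
 \int_{D_r^t}\Phi(w)+\frac1\gamma\int_s^t\!\!\int_{D_r^\tau}|\nabla_vw|^p
 \le\int_{D_R^s}\Phi(w)+\frac{\gamma}{(R-r)^p}\int_s^t\!\!\int_{D_R^\tau}W .
\end{equation}
\end{definition}

Taking $\xi'=0$ in \eqref{e:phi2} gives $\Phi(w)\le\gamma W$. The classes are
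preserved, with the same $\gamma$, by restriction to open subsets, by
multiplication by positive constants, and by the changes of variables
$z\mapsto z_0\circ S_r(z)$.

\begin{lemma}[Examples]\label{l:examples}
Let $\gamma'=\max(\gamma,2^p)$.
\begin{enumerate}
\item[\rm(a)] If $u\in\DG_p^+(\Omega,\gamma)$, then
 $u_+\in\E^+(\Omega,\gamma')$. If $0\le u\in\DG_p^-(\Omega,\gamma)$, then
 $u\in\E^-(\Omega,\gamma')$.
\item[\rm(b)] Non-negative weak sub-solutions (resp.\ super-solutions) of
 \eqref{e:trud} belong to $\E^+$ (resp.\ $\E^-$), with a constant depending
 only on $p,\lambda,\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $\Phi(\xi)=\xi^p$, divide \eqref{e:dg} by $k^p$ and use
$w^p\le W$. Part (b) is proved in Appendix~\ref{a:energy}.
\end{proof}

\subsection{Gradient estimate and log-transform}

\begin{lemma}[Gradient estimate]\label{l:grad}
If $u\in\E^\pm(\Omega,\gamma)$, $k>0$, $Q_R(z_0)\Subset\Omega$ and $0<r<R$, then
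\[
 \int_{Q_r(z_0)}|\nabla_vw|^p\le\frac{2\gamma^2}{(R-r)^p}\int_{Q_R(z_0)}W .
\]
\end{lemma}

\begin{proof}
Drop the first term of \eqref{e:energy}, let $t\uparrow t_0$, and average over
$s\in(t_0-R^p,t_0-r^p)$. Then use $\Phi(w)\le\gamma W$ and
$R^p-r^p\ge(R-r)^p$.
\end{proof}

\begin{lemma}[Log-transform]\label{l:log}
Let $u\in\E^-(\Omega,\gamma)$, let $U\Subset\Omega$, and let $L\ge1$ be an
integer. The function $H=\min\big(L,(-\ln u)_+\big)$ satisfies
\[ \int_U|\nabla_vH|^p\le CL, \]
where $C$ depends only on $d,p,\gamma,U$ and $\Omega$.
\end{lemma}

\begin{proof}
Let $w_j=(1-e^ju)_+$, which corresponds to the level $k=e^{-j}$. Cover
$\overline U$ by finitely many cylinders $Q_{R/2}(z_i)$ with
$Q_R(z_i)\Subset\Omega$. Since $W\le2^p$, Lemma~\ref{l:grad} gives
$\int_U|\nabla_vw_j|^p\le C$ with $C$ independent of $j$. On
$\{e^{-j-1}\le u<e^{-j}\}$ we have $|\nabla_vH|\le e|\nabla_vw_j|$. Outside the
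union of these sets over $0\le j<L$, we have $\nabla_vH=0$. It remains to sum
over $j$.
\end{proof}

\section{A pseudo-Poincar\'e inequality}\label{s:pp}

In this section we prove Theorem~\ref{t:pp}. Let $\delta=R-r$ and
$r_j=r+j\delta/4$ for $0\le j\le4$. Since $\frac12\le r<R\le1$, there is
$c=c(p)\in(0,1)$ such that
\begin{equation}\label{e:nest}
 \overline{Q_{2\rho}(z)}\subset Q_{r_{j+1}}\qquad\text{if }
 z\in Q_{r_j},\quad 0\le j\le3,\quad 0<\rho\le c\delta .
\end{equation}
Choose $\chi\colon\R^{1+2d}\to[0,1]$ with Lipschitz constant
$\lesssim1/\delta$, equal to $1$ in $Q_{r_1}$ and to $0$ in
$\{t<0\}\setminus Q_{r_2}$. We set
\[
 G=\chi g,\qquad \bar M=\frac M\delta,\qquad \theta=\frac a{2(p+1)} .
\]
The function $G$ vanishes outside $Q_{r_2}$.

We write $\|\cdot\|$ for the norm of $L^1(\R^{1+2d})$. For $F\in L^1$ and a
measure preserving bijection $\Psi$, let
\[ [F;\Psi]=\int|F(\Psi z)-F(z)|\dd z . \]
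Then $[F;\Psi^{-1}]=[F;\Psi]$ and $[F;\Psi\Psi']\le[F;\Psi]+[F;\Psi']$. Finally,
with $D_\rho=B_{\rho^{p+1}}\times B_\rho$, the average of $F$ over a slice is
\[
 F_\rho(t,x,v)=\frac1{|D_\rho|}\int_{D_\rho}F(t,x+h,v+\sigma)\dd h\dd\sigma .
\]
This is a Euclidean convolution in $(x,v)$. It commutes with $X_h$, with
$V_\sigma$, and with the averages at other scales.

\begin{lemma}[Translations in velocity]\label{l:v}
For all $\sigma\in\R^d$ and $\rho>0$,
\[ [G_\rho;V_\sigma]\le[G;V_\sigma]\lesssim\bar M|\sigma|^a. \]
\end{lemma}

\begin{proof}
The first inequality is clear. If $|\sigma|>\delta/4$, the second one follows
from $[G;V_\sigma]\le2M$. Otherwise we write
\[
 |G(V_\sigma z)-G(z)|\le\chi(z)\,|g(V_\sigma z)-g(z)|
 +\frac{C|\sigma|}\delta\,g(V_\sigma z).
\]
The first term vanishes unless $z\in Q_{r_2}$, and then $V_\sigma z\in Q_R$. We
conclude with \eqref{e:hyp-v}.
\end{proof}

The next lemma is the only place where it matters that the initial energy has
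coefficient~$1$.

\begin{lemma}[Free transport over short times]\label{l:t}
If $0<\rho\le1$ and $|\tau|\le\rho^{p+1/2}$, then
\[ [G_\rho;Y_\tau]\lesssim\bar M\rho^\theta. \]
\end{lemma}

\begin{proof}
If $\rho>c\delta$, it is enough to use $[G_\rho;Y_\tau]\le2M$. We thus assume
$\rho\le c\delta$ and, by symmetry, $\tau>0$.
\medskip

\noindent\textsc{Step 1: a one-sided bound.}
Let $\eps=\rho^\theta$, $\rho'=(1+\eps)\rho$ and
$\omega=|D_{\rho'}|/|D_\rho|=(1+\eps)^{(p+2)d}$. If $z=(t,x,v)\in Q_{r_3}$, then
\eqref{e:nest} shows that $Q_{\rho'}(Y_\eta z)\Subset Q_R$ for all small
$\eta>0$. We apply \eqref{e:hyp-t} in this cylinder between the times $t-\tau$
and $t$. On each line of free transport, countably many such cylinders suffice.
Fubini's theorem therefore gives, for almost every
$(z,\tau)\in Q_{r_3}\times(0,\rho^p)$,
\[
 g_\rho(z)\le\omega\,g_{\rho'}(Y_{-\tau}z)
 +\frac{\omega}{(\eps\rho)^p}\int_0^\tau W_{\rho'}(Y_{-s}z)\dd s .
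\]
The function $\omega g_{\rho'}-g_\rho$ is non-negative, and its integral is
$(\omega-1)\|g\|\lesssim\eps M$. Hence
\begin{equation}\label{e:onesided}
 \int_{Q_{r_3}}\big(g_\rho(z)-g_\rho(Y_{-\tau}z)\big)_+\dd z
 \lesssim\Big(\eps+\frac{\tau}{(\eps\rho)^p}\Big)M .
\end{equation}
Both sides are continuous in $\tau$, so this holds for every
$\tau\in(0,\rho^p)$. For $\tau\le\rho^{p+1/2}$ we have
$\tau(\eps\rho)^{-p}\le\rho^{1/2-p\theta}\le\rho^\theta$, and the right hand
side is $\lesssim\rho^\theta M$.
\medskip

\noindent\textsc{Step 2: a two-sided bound.}
Let $z\in Q_{r_3}$. The averages at $z$ and at $Y_{-\tau}z$ only involve points
at distance at most $4\rho$ from $z$. Therefore
\[
 G_\rho(z)-G_\rho(Y_{-\tau}z)\le
 \chi(z)\big(g_\rho(z)-g_\rho(Y_{-\tau}z)\big)
 +\frac{C\rho}{\delta}\big(g_\rho(z)+g_\rho(Y_{-\tau}z)\big).
\]
If $z\notin Q_{r_3}$, then $G_\rho(z)=0$ by \eqref{e:nest}, so the left hand
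side is non-positive. With \eqref{e:onesided} we obtain
\[
 \int_{\R^{1+2d}}\big(G_\rho(z)-G_\rho(Y_{-\tau}z)\big)_+\dd z
 \lesssim\bar M\rho^\theta .
\]
The difference $G_\rho(z)-G_\rho(Y_{-\tau}z)$ has integral zero over
$\R^{1+2d}$. Its negative part thus satisfies the same bound.
\end{proof}

\begin{lemma}[Translations in position]\label{l:x}
If $0<\rho\le1$ and $|h|\le(2\rho)^{p+1}$, then
\[ [G_\rho;X_h]+\|G-G_\rho\|\lesssim\bar M\rho^\theta . \]
\end{lemma}

\begin{proof}
Let $\tau=\rho^{p+1/2}$ and $\sigma=h/\tau$, so that
$|\sigma|\le2^{p+1}\rho^{1/2}$. A direct computation gives
\[ X_h=V_{-\sigma}Y_\tau V_\sigma Y_{-\tau}. \]
By Lemmas~\ref{l:v} and~\ref{l:t},
\[
 [G_\rho;X_h]\le2[G_\rho;V_\sigma]+2[G_\rho;Y_\tau]
 \lesssim\bar M(\rho^{a/2}+\rho^\theta)\lesssim\bar M\rho^\theta .
\]
Using Lemma~\ref{l:v} again, we see that $G_\rho$ is at distance
$\lesssim\bar M\rho^\theta$ from each of its translates by an element of
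$D_{2\rho}$. We average these translates, at the scale $\rho$ and at the scale
$\rho/2$, and get
\[
 \|(G_\rho)_{\rho/2}-G_\rho\|+\|(G_{\rho/2})_\rho-G_{\rho/2}\|
 \lesssim\bar M\rho^\theta .
\]
The two double averages are equal, so
$\|G_\rho-G_{\rho/2}\|\lesssim\bar M\rho^\theta$. Since $G_{2^{-j}\rho}\to G$ in
$L^1$, summing over dyadic scales gives the bound on $\|G-G_\rho\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pp}]
For $|h|\le\rho^{p+1}$, Lemma~\ref{l:x} gives
$[G;X_h]\lesssim\bar M\rho^\theta$. For $0<|s|\le1$, Lemmas~\ref{l:t}
and~\ref{l:x} at the scale $|s|^{1/(p+1)}$ give
$[G;Y_s]\lesssim\bar M|s|^\beta$, because $\beta=\theta/(p+1)$. If
$y=(s,h,\sigma)\in Q_\rho$, then $z\circ y=V_\sigma X_hY_sz$, and so
\[
 \int|G(z\circ y)-G(z)|\dd z\lesssim\bar M\rho^\beta .
\]
Averaging over $y\in Q_\rho$ gives the desired inequality for $G$. If
$\rho\le c\delta$ and $z\in Q_r$, then $G=g$ at $z$ and in $Q_\rho(z)$ by
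\eqref{e:nest}, and the theorem follows. If $\rho>c\delta$, the left hand side
in the theorem is at most $2M\lesssim\bar M\rho^\beta$.
\end{proof}

\section{The local upper bound}\label{s:upper}

We first apply Theorem~\ref{t:pp} to the energy density $\Phi(w)$. Estimate
\eqref{e:sob} below plays the role of the Sobolev inequality.

\begin{lemma}[Regularity of the energy density]\label{l:density}
Let $u\in\E^\pm(\Omega,\gamma)$ with $Q_1\Subset\Omega$. Let $k>0$,
$\frac12\le r<R\le1$, $R'=(r+R)/2$ and $g=\Phi(w)\un_{Q_{R'}}$. For
$0<\rho\le1$,
\begin{equation}\label{e:density}
 \int_{Q_r}\Big|g(z)-\frac1{|Q_\rho|}\int_{Q_\rho(z)}g\Big|\dd z
 \lesssim\frac{\rho^\beta}{(R-r)^2}\int_{Q_R}W .
\end{equation}
Moreover, with $\kappa=\beta/(n+\beta)$, every measurable set $E\subset Q_r$
satisfies
\begin{equation}\label{e:sob}
 \int_E\Phi(w)\lesssim\frac{|E|^\kappa}{(R-r)^2}\int_{Q_R}W .
\end{equation}
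\end{lemma}

\begin{proof}
If $z$ and $V_\sigma z$ lie in $Q_{R'}$, then \eqref{e:phi2} gives
\[
 |g(V_\sigma z)-g(z)|\lesssim
 \big(W(V_\sigma z)+W(z)\big)^{1-a/p}\,|w(V_\sigma z)-w(z)|^a .
\]
The set $Q_{R'}$ is convex. By H\"older's inequality and Lemma~\ref{l:grad}, the
integral of the right hand side over such points $z$ is
\[
 \lesssim\Big(\int_{Q_R}W\Big)^{1-a/p}
 \Big(|\sigma|^p\int_{Q_{R'}}|\nabla_vw|^p\Big)^{a/p}
 \lesssim\frac{|\sigma|^a}{R-r}\int_{Q_R}W .
\]
Together with \eqref{e:energy}, this shows that $g$ and $\gamma W\un_{Q_{R'}}$
satisfy the assumptions of Theorem~\ref{t:pp} for the radii $r<R'$, with
$M=C(R-r)^{-1}\int_{Q_R}W$. This proves \eqref{e:density}.

The average of $g$ over $Q_\rho(z)$ is at most
$\gamma|Q_\rho|^{-1}\int_{Q_R}W$. Hence
\[
 \int_Eg\lesssim\Big(\frac{\rho^\beta}{(R-r)^2}+\frac{|E|}{|Q_\rho|}\Big)
 \int_{Q_R}W ,
\]
and \eqref{e:sob} follows with $\rho=(|E|/|Q_1|)^{1/(n+\beta)}$.
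\end{proof}

\begin{lemma}[First De Giorgi lemma]\label{l:first}
There is a universal $\nu\in(0,1)$ such that the following holds for all
$Q_R(z_0)\Subset\Omega$ and $k>0$.
\begin{enumerate}
\item[\rm(a)] If $u\in\E^-(\Omega,\gamma)$ and
 $|\{u<k\}\cap Q_R(z_0)|\le\nu|Q_R|$, then $u\ge k/2$ in $Q_{R/2}(z_0)$.
\item[\rm(b)] If $u\in\E^+(\Omega,\gamma)$ and
 $\int_{Q_R(z_0)}u^p\le\nu k^p|Q_R|$, then $u\le2k$ in $Q_{R/2}(z_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance we assume $z_0=0$ and $R=k=1$. Let $r_j=(1+2^{-j})/2$. Take
$k_j=(1+2^{-j})/2$ in case (a) and $k_j=2-2^{-j}$ in case (b). Define $w_j,W_j$
by \eqref{e:w} at the level $k_j$, and set
\[
 M_j=\int_{Q_{r_j}}W_j,\qquad E_j=Q_{r_{j+1}}\cap\{w_{j+1}>0\}.
\]
In both cases $w_{j+1}\le w_j$, and $w_j\ge2^{-j-2}$ in $E_j$. Thus
$|E_j|\le M_j$ and, by \eqref{e:phi1},
\[
 W_{j+1}\le(1+w_j)^p\le\gamma\,2^{(j+2)(p+2)}\,\Phi(w_j)\quad\text{in }E_j .
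\]
Estimate \eqref{e:sob} now gives $M_{j+1}\le C^{j+1}M_j^{1+\kappa}$ with $C$
universal. Since $M_0\le2^p\nu|Q_1|$, we get $M_j\to0$ if $\nu$ is small enough.
Finally, the subset of $Q_{1/2}$ where the conclusion fails has measure at most
$M_j$ for every $j$.
\end{proof}

\begin{proposition}[Local upper bound]\label{p:upper}
Let $u\in\E^+(\Omega,\gamma)$, let $U\Subset U'\Subset\Omega$ be open, and let
$q>0$. Then $\sup_Uu\le C\|u\|_{L^q(U')}$ with $C=C(d,p,\gamma,q,U,U')$.
\end{proposition}

\begin{proof}
Lemma~\ref{l:first}(b) gives
$\sup_{Q_{R/2}(z_0)}u\lesssim R^{-n/p}\|u\|_{L^p(Q_R(z_0))}$ whenever
$Q_R(z_0)\Subset\Omega$. In particular $u$ is locally bounded. By H\"older's
inequality we may assume $q<p$.

Let $U_s$ be the Euclidean $s$-neighborhood of $U$, and choose $s_0\in(0,1)$
with $U_{s_0}\subset U'$. If $0<s<s'\le s_0$, every point of $U_s$ lies in a
cylinder $Q_{R/2}(z_0)$ such that $Q_R(z_0)\subset U_{s'}$ and $R=c(s'-s)$, with
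$c>0$ depending only on $p$ and $U'$. Hence $m(s)=\sup_{U_s}u$ satisfies
\[
 m(s)\le\frac{C\,m(s')^{1-q/p}}{(s'-s)^{n/p}}\|u\|_{L^q(U')}^{q/p}
 \le\frac12m(s')+\frac{C}{(s'-s)^{n/q}}\|u\|_{L^q(U')} .
\]
We iterate along the points $s_0(1-\frac1{j+2})$, $j\ge0$. The result follows
because $m(s_0)<\infty$ and $\sum_j2^{-j}(j+3)^{2n/q}<\infty$.
\end{proof}

\section{The weak Harnack inequality}\label{s:harnack}

In this section $\Omega=I\times B^x\times B^v$ is a cylindrical domain. We first
expand positivity in $v$, then in $(t,x)$, and finally from sets of small
measure.

\begin{lemma}[Expansion of positivity in velocity]\label{l:velocity}
Let $O\subset I\times B^x$ be open, let $B\subset B^v$ be an open ball, and let
$z\in O\times B^v$. There exist a neighborhood $\mathcal N$ of $z$ and $c>0$
such that every $u\in\E^-(\Omega,\gamma)$ with $u\ge1$ in $O\times B$ satisfies
$u\ge c$ in $\mathcal N$.
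\end{lemma}

\begin{proof}
Choose an open set $O'\Subset O$ and a ball $B'\Subset B^v$ meeting $B$, such
that $z\in O'\times B'$. Then choose $Q_\rho(z')\Subset O'\times B'$ with
$z\in\mathcal N:=Q_{\rho/2}(z')$. Let $H$ be the function of Lemma~\ref{l:log}.
For almost every $(t,x)\in O'$, the function $H(t,x,\cdot)$ vanishes in
$B\cap B'$. The Poincar\'e inequality in $B'$ gives
\[
 L^p\,|\{u<e^{-L}\}\cap Q_\rho(z')|\le\int_{O'\times B'}H^p
 \le C\int_{O'\times B'}|\nabla_vH|^p\le CL,
\]
with $C$ independent of $u$ and $L$. Since $p>1$, we can fix $L$ such that
$CL^{1-p}\le\nu|Q_\rho|$. Lemma~\ref{l:first}(a) then gives $u\ge e^{-L}/2$ in
$\mathcal N$.
\end{proof}

\begin{lemma}[Expansion of positivity]\label{l:pop}
Let $U_0\subset\Omega$ and $U_1\Subset\Omega$ be open. Assume that for every
$z'\in\overline{U_1}$ there is $z\in U_0$ with $z\prec z'$. Then there exists
$\ell>0$, depending only on $d,p,\gamma,\Omega,U_0,U_1$, such that every
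$u\in\E^-(\Omega,\gamma)$ with $u\ge1$ in $U_0$ satisfies $u\ge\ell$ in $U_1$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the family of all $u\in\E^-(\Omega,\gamma)$ with $u\ge1$ in
$U_0$. Let $\mathcal P$ be the set of points of $\Omega$ having a neighborhood
in which all members of $\mathcal F$ are bounded below by one and the same
positive constant. The set $\mathcal P$ is open and contains $U_0$, and
$\mathcal F$ has a common positive lower bound on each compact subset of
$\mathcal P$. By Lemma~\ref{l:velocity}, $\mathcal P=P\times B^v$ for some open
set $P\subset I\times B^x$.

We have to show that $\overline{U_1}\subset\mathcal P$. It is enough to prove
the following: if $y_0\in P$, $v_0\in B^v$, $e=(1,v_0)$, $T>0$ and
$y_0+Te\in I\times B^x$, then $y_0+Te\in P$. Assume that this fails.
\medskip

\noindent\textsc{Step 1: a contact point.}
For $s\in[0,T]$, let $\mathcal B_s\subset\R^{1+d}$ be the open Euclidean ball of
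center $y(s)=y_0+se$ and radius $\eta(s)=\eta_0(2-s/T)$. Since $I\times B^x$ is
convex, we can choose $\eta_0>0$ so small that
$\overline{\mathcal B_s}\subset I\times B^x$ for all $s$, and
$\overline{\mathcal B_0}\subset P$. Let $s_*\in(0,T]$ be the first $s$ such that
$\overline{\mathcal B_s}\not\subset P$. Then $\mathcal B_{s_*}\subset P$, and
there is a point $y_*\in\partial\mathcal B_{s_*}\setminus P$. The function
$|y_*-y(s)|^2-\eta(s)^2$ is positive for $s<s_*$ and vanishes at $s_*$. Its
derivative at $s_*$ is non-positive, which means that
\[ b:=e\cdot\big(y_*-y(s_*)\big)\ge\eta(s_*)\,\eta_0/T>0 . \]

\noindent\textsc{Step 2: positivity near the contact point.}
Let $z_*=(y_*,v_0)$, $\eps=\min(\nu/2,2^{-p-1})$ and $z_\rho=Y_{\eps\rho^p}z_*$.
Then $z_*\in Q_{\rho/2}(z_\rho)$, and $Q_\rho(z_\rho)\Subset\Omega$ for small
$\rho$. The points of $\overline{Q_\rho(z_\rho)}$ have the form
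$(y_*+se+(0,h),v)$ with
\[
 (\eps-1)\rho^p\le s\le\eps\rho^p,\qquad |h|\le\rho^{p+1},\qquad
 |v-v_0|\le\rho .
\]
Let $\Sigma$ be the compact subset on which $s\le-\eps\rho^p$. On $\Sigma$ we
have
\[
 |y_*+se+(0,h)-y(s_*)|^2\le\eta(s_*)^2-2\eps b\rho^p+O(\rho^{p+1}).
\]
We fix $\rho$ so small that
$\Sigma\subset\mathcal B_{s_*}\times B^v\subset\mathcal P$. There is then $k>0$
such that $u\ge k$ in $\Sigma$ for all $u\in\mathcal F$. Moreover
$|Q_\rho(z_\rho)\setminus\Sigma|=2\eps|Q_\rho|\le\nu|Q_\rho|$. By
Lemma~\ref{l:first}(a), every $u\in\mathcal F$ satisfies $u\ge k/2$ in
$Q_{\rho/2}(z_\rho)$. Thus $z_*\in\mathcal P$, which contradicts $y_*\notin P$.
\end{proof}

For the next lemma, let $R_0=2^{p+3}$ and
$\Omega_0=(-R_0,R_0)\times B_{R_0}\times B_{R_0}$.

\begin{lemma}[Positivity from a set of small measure]\label{l:measure}
There exist universal constants $c,N>0$ with the following property. If
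$u\in\E^-(\Omega_0,\gamma)$ and
\[ |\{u\ge1\}\cap Q_{1/4}|\ge\mu|Q_{1/4}| \]
for some $\mu\in(0,1]$, then $u\ge c\mu^N$ in some cylinder
$Q_r(z')\subset\Omega_0$ with $\frac12<r\le1$.
\end{lemma}

\begin{proof}
\textsc{Step 1: clustering.}
We apply \eqref{e:density} with $k=1$ and with the radii $\frac12$ and $1$. Here
$W\le2^p$, and $g$ vanishes where $u\ge1$. For each $\rho\in(0,\frac14]$ there
is therefore a point $z\in Q_{1/4}$ such that
\[
 \frac1{|Q_\rho|}\int_{Q_\rho(z)}g\lesssim\frac{\rho^\beta}{\mu}.
\]
We have $Q_\rho(z)\subset Q_{1/2}$. By \eqref{e:phi1},
$g\ge\gamma^{-1}2^{-p-2}$ in $\{u<\frac12\}\cap Q_{1/2}$. We take
$\rho=c_1\mu^{1/\beta}$ with $c_1$ small and universal, and obtain
$|\{u<\frac12\}\cap Q_\rho(z)|\le\nu|Q_\rho|$. Lemma~\ref{l:first}(a) gives
\[ u\ge\tfrac14\quad\text{in }Q_{\rho/2}(z). \]

\noindent\textsc{Step 2: doubling the radius.}
Consider the domain $\Omega_*=(-2,2^{p+2})\times B_{2^{p+2}}\times B_3$ and the
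sets
\[
 U_0=Q_1,\qquad
 U_1=Q_2\big((2^{p+1},0,0)\big)=(2^p,2^{p+1})\times B_{2^{p+1}}\times B_2 .
\]
In $\Omega_*$ we have $(-\frac12,0,0)\prec z'$ for all $z'\in\overline{U_1}$.
Lemma~\ref{l:pop} thus provides a universal constant $\ell_0\in(0,1)$. By
invariance, whenever $\bar z\circ S_r(\Omega_*)\subset\Omega_0$ and $k>0$,
\begin{equation}\label{e:double}
 u\ge k\ \text{ in }Q_r(\bar z)\quad\Longrightarrow\quad
 u\ge\ell_0k\ \text{ in }Q_{2r}\big(Y_{2(2r)^p}\bar z\big).
\end{equation}

\noindent\textsc{Step 3: iteration.}
Let $r_i=2^{i-1}\rho$, and let $j$ be the integer such that $\frac12<r_j\le1$.
For $0\le i\le j$, set $\tau_i=\sum_{l=1}^i2r_l^p$ and $z_i=Y_{\tau_i}z$. Since
$\tau_i\le4$ and $z\in Q_{1/4}$, our choice of $R_0$ ensures that
$z_i\circ S_{r_i}(\Omega_*)\subset\Omega_0$. Applying \eqref{e:double} $j$
times, we get $u\ge\ell_0^j/4$ in $Q_{r_j}(z_j)$. Since $2^j\le2/\rho$, the
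lemma holds with $N=\beta^{-1}\log_2(1/\ell_0)$.
\end{proof}

\begin{proposition}[Weak Harnack inequality]\label{p:whi}
Let $q_0=1/(2N)$, and let $(U_-,U_+)$ be admissible in $\Omega$. Every
$u\in\E^-(\Omega,\gamma)$ satisfies $\|u\|_{L^{q_0}(U_-)}\le C\inf_{U_+}u$, with
$C=C(d,p,\gamma,\Omega,U_-,U_+)$.
\end{proposition}

\begin{proof}
The relation $\prec$ is open. By compactness, there is an open set $U_-'$ with
$U_-\Subset U_-'\Subset\Omega$ such that $(U_-',U_+)$ is admissible. For
$r_0\in(0,1)$ small enough, we can cover $\overline{U_-}$ by finitely many
cylinders $Q^i=Q_{r_0/4}(z_i)$ such that
$z_i\circ S_{r_0}(\Omega_0)\subset U_-'$.

Velocities are bounded in $\Omega$. There is thus $\eta>0$ such that every
cylinder $Q_r(z')\subset U_-'$ with $r\ge r_0/2$ contains a Euclidean ball of
radius $2\eta$. Fix a finite cover of $U_-'$ by Euclidean balls of radius
$\eta$. Each of these cylinders contains one ball of the cover. We apply
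Lemma~\ref{l:pop} with $U_1=U_+$ to each ball of the cover that lies in $U_-'$.
This gives one constant $\ell>0$ such that, for all these cylinders and all
$k>0$,
\[
 u\ge k\ \text{ in }Q_r(z')\quad\Longrightarrow\quad
 u\ge\ell k\ \text{ in }U_+ .
\]

Let $m=\inf_{U_+}u$ and $\mu_i(k)=|\{u\ge k\}\cap Q^i|/|Q^i|$. We apply
Lemma~\ref{l:measure} to $k^{-1}u(z_i\circ S_{r_0}(\cdot))$ and obtain
$m\ge\ell c\,k\,\mu_i(k)^N$. In other words,
\[ \mu_i(k)\le C(m/k)^{2q_0}\qquad\text{for all }k>0 . \]
If $m=0$, then $u=0$ in $Q^i$. Otherwise,
\[
 \frac1{|Q^i|}\int_{Q^i}u^{q_0}=q_0\int_0^\infty k^{q_0-1}\mu_i(k)\dd k
 \le m^{q_0}+Cm^{2q_0}\int_m^\infty k^{-q_0-1}\dd k\le Cm^{q_0}.
\]
It remains to sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:trud}]
By Lemma~\ref{l:examples}, conclusion (i) is a case of
Proposition~\ref{p:upper} and conclusion (ii) is a case of
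Proposition~\ref{p:whi}. For (iii), take $U_-'$ as in the previous proof. Then
\[ \sup_{U_-}u\le C\|u\|_{L^{q_0}(U_-')}\le C\inf_{U_+}u . \]
Conclusion (iv) of Theorem~\ref{t:main} is proved in Appendix~\ref{a:holder}.
\end{proof}

\section{A counterexample}\label{s:sharp}

The slices of a cylinder of radius $R$ have width $R^{p+1}$ in $x$, and they
move by at most $R^p$ when $|v_0|\le1$. We therefore look for sets whose density
hardly changes between these two scales. The construction is a martingale, and
it treats neighboring intervals as in J.-P.~Kahane's constructions of singular
measures \cite{kahane}.

\begin{lemma}[A slowly varying partition]\label{l:partition}
Let $K>1$. Up to null sets, $\R^d$ can be partitioned into sets $E_m$, $m\ge1$,
which are $\mathbb Z^d$-periodic and have the following properties.
\begin{enumerate}
\item[\rm(a)] We have $|E_m\cap[0,1]^d|=2^{-m}$. For every ball $B$ there is
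 $c_B>0$ such that $|E_m\cap B|\ge c_B2^{-m}$ for all $m$.
\item[\rm(b)] If $0<R\le1$ and $|x-x'|\le R^p$, then for all $m$,
 \[ |E_m\cap B_{R^{p+1}}(x)|\le K\,|E_m\cap B_{R^{p+1}}(x')| . \]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\eps\in(0,\frac1{2\sqrt d})$ so small that, with
$\Theta=\frac{1+\eps}{1-\eps}$,
\begin{equation}\label{e:eps}
 \Theta^2\Big(\frac{1+\sqrt d\,\eps}{1-\sqrt d\,\eps}\Big)^d\le K .
\end{equation}
Fix an integer $L\ge5+\log_4(1/\eps)$ and set $j_i=3^iL$ for $i\ge0$. Fix also a
sequence $(m_i)_{i\ge0}$ that takes each value $m\ge1$ infinitely often.
\medskip

\noindent\textsc{Step 1: construction.}
The intervals of generation $j$ are the intervals $[l4^{-j},(l+1)4^{-j})$ with
$l\in\mathbb Z$. Let $\psi_j\colon\R\to\R$ take the values $0,1,-1,0$, from left
to right, on the four children of each interval of generation $j-1$. We define
functions $\pi_j^m$ on $\R$ as follows. We start with $\pi_0^m=2^{-m}$. If $j$
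is not one of the $j_i$, we let $\pi_j^m=\pi_{j-1}^m$. If $j=j_i$, we let
\[
 \pi_j^m=\pi_{j-1}^m
 \Big(1+\eps\psi_j\big(\un_{\{m=m_i\}}-\pi_{j-1}^{m_i}\big)\Big).
\]
By induction, $\pi_j^m>0$ and $\sum_m\pi_j^m=1$, and the factor in parentheses
lies in $[1-\eps,1+\eps]$. Moreover $\pi_j^m$ is $1$-periodic and constant on
intervals of generation $j$.

For each $m$, the sequence $(\pi_j^m)_j$ is a bounded martingale on $[0,1)$. It
converges almost everywhere and in $L^1$ to some $\pi^m$. When $j=j_i$ and
$m_i=m$, its increment is $\eps\psi_j\pi_{j-1}^m(1-\pi_{j-1}^m)$. The $\psi_j$
are independent, so almost everywhere $|\psi_j|=1$ for infinitely many such $j$.
Hence $\pi^m\in\{0,1\}$ almost everywhere. Fatou's lemma gives
$\sum_m\pi^m\le1$. Since $\int_0^1\pi^m=2^{-m}$, equality holds almost
everywhere.

The sets $E_m=\{\pi^m=1\}\times\R^{d-1}$ thus form a partition. Call a product
of $d$ intervals of generation $j$ a cube of generation $j$. The density of
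$E_m$ in such a cube is the value of $\pi_j^m$ on its first factor. This value
is at least $(1-\eps)^j2^{-m}$, which proves (a).
\medskip

\noindent\textsc{Step 2: neighboring intervals.}
We claim that the values of $\pi_j^m$ on two adjacent intervals of generation
$j$ have ratio at most $\Theta$. This is clear if $j=0$ or if the two intervals
have the same parent. Otherwise they are extreme children of adjacent parents.
Then $\psi_j$ vanishes on both, and the claim follows by induction on $j$.
\medskip

\noindent\textsc{Step 3: proof of (b).}
Let $\varrho=R^{p+1}$ and define $j$ by $4^{-j}\le\eps\varrho<4^{1-j}$. Let
$j'\ge0$ be the least integer such that $4^{-j'-1}<3R^p$. Then $j'\le j$.
Moreover $\varrho\ge R^{2p}>4^{-2j'-4}$, and so $j\le2j'+L$. Since
$j_{i+1}\ge2j_i+L$, at most one $j_i$ lies in $(j',j]$. Therefore
\[ 1-\eps\le\pi_j^m/\pi_{j'}^m\le1+\eps . \]
The projections of $B_\varrho(x)$ and $B_\varrho(x')$ on the first axis lie in
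one open interval of length $3R^p$. If $j'\ge1$, this interval meets at most two
intervals of generation $j'$, and they are adjacent. If $j'=0$, then
$\pi_{j'}^m$ is constant. By Step~2, the densities of $E_m$ in the cubes of
generation $j$ that meet $B_\varrho(x)\cup B_\varrho(x')$ are thus within a
factor $\Theta^2$ of each other.

These cubes have diameter at most $\sqrt d\,\eps\varrho$. Those that meet
$B_\varrho(x)$ have total volume at most $(1+\sqrt d\,\eps)^d|B_\varrho|$. Those
contained in $B_\varrho(x')$ have total volume at least
$(1-\sqrt d\,\eps)^d|B_\varrho|$. Now (b) follows from \eqref{e:eps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
We take
\[
 u_1=\sum_{m\ge1}\frac{2^{m/p}}{m^2}\un_{E_m}(x),\qquad u_2=\un_{E_1}(x).
\]
Lemma~\ref{l:partition}(a) shows that these functions are in
$L^p_{\mathrm{loc}}$ and have the stated behavior in every open set. Each
function $(u_i-k)_\pm^p$ is a combination of the $\un_{E_m}$ with non-negative
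coefficients. If $Q_R(z_0)\subset\R^{1+d}\times B_1$, then $R\le1$ and
$|v_0|\le1$. The centers of $D_R^s$ and $D_R^t$ are then at distance at most
$R^p$, and \eqref{e:slices} follows from Lemma~\ref{l:partition}(b).
\end{proof}

\appendix

\section{Appendix: the energy inequality for the Trudinger equation}
\label{a:energy}

\begin{proof}[Proof of Lemma~\ref{l:examples}\,{\rm(b)}]
The upper sign refers to sub-solutions and the lower sign to super-solutions.
Let $p'=p/(p-1)$. The functions $f=u^{p-1}$ and
$F=\mathcal A(t,x,v,u,\nabla_vu)$ are in $L^{p'}_{\mathrm{loc}}$, and
$\pm(\T f-\nabla_v\cdot F)\le0$. We take
\[ \Phi_\pm(\xi)=(p-1)\int_0^\xi(1\pm s)^{p-2}s\dd s,\qquad \xi\in J_\pm . \]

\noindent\textsc{Step 1: properties of $\Phi_\pm$.}
For $s\in[\xi/4,\xi/2]$ we have $(1+\xi)/4\le1\pm s\le1+\xi$. Hence
$\Phi_\pm(\xi)\ge c(p)\xi^2(1+\xi)^{p-2}$, which implies \eqref{e:phi1}.
Property \eqref{e:phi2} follows from $\Phi_+'(\xi)\le(p-1)(1+\xi)^{p-1}$ and
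from
\[
 |\Phi_-(\xi)-\Phi_-(\xi')|\le|(1-\xi)^{p-1}-(1-\xi')^{p-1}|
 \le p\,|\xi-\xi'|^a .
\]

\noindent\textsc{Step 2: a chain rule.}
Let $\varphi\in C^1([0,\infty))$ be non-negative, with $\varphi'$ compactly
supported in $(0,\infty)$. Define $b$ by $b(s^{p-1})=\varphi(s)$; it has the same
properties as $\varphi$. Let $\mathsf B$ be the primitive of $b$ that vanishes
at $k^{p-1}$.

We denote by a subscript $\eps$ the convolution with a non-negative mollifier
in the variables $(t,x)$ only. It commutes with $\T$ and $\nabla_v$, and
$\T f_\eps\in L^{p'}_{\mathrm{loc}}$. We claim that, along a subsequence,
\begin{equation}\label{e:conv}
 \nabla_v\big(b(f_\eps)\big)\to\nabla_v\big(\varphi(u)\big)
 \quad\text{in }L^p_{\mathrm{loc}} .
\end{equation}
If $p\le2$, this follows from $\nabla_vf\in L^p_{\mathrm{loc}}$. If $p>2$, then
$\nabla_vf=(p-1)u^{p-2}\nabla_vu\in L^{p'}_{\mathrm{loc}}$, so the convergence
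holds almost everywhere along a subsequence. Moreover
$u^{(p-2)p'}=f^{\vartheta}$ with $\vartheta=p(p-2)/(p-1)^2\in(0,1)$. The
inequalities of H\"older and Jensen give
\[
 |\nabla_vf_\eps|\le(p-1)\,f_\eps^{\vartheta/p'}
 \big[(|\nabla_vu|^p)_\eps\big]^{1/p}.
\]
Since $b'$ has compact support, we get
$|\nabla_v(b(f_\eps))|^p\le C(|\nabla_vu|^p)_\eps$. The right hand side
converges in $L^1_{\mathrm{loc}}$, and Vitali's theorem yields \eqref{e:conv}.

Let $\phi\ge0$ be Lipschitz with compact support in $\Omega$. By density, we may
test the inequality $\pm(\T f_\eps-\nabla_v\cdot F_\eps)\le0$ against
$b(f_\eps)\phi$. We use $b(f_\eps)\T f_\eps=\T(\mathsf B(f_\eps))$ and let
$\eps\to0$. This gives
\begin{equation}\label{e:chain}
 \pm\Big(-\int\Psi(u)\,\T\phi+\int F\cdot\nabla_v\big(\varphi(u)\phi\big)\Big)
 \le0,\qquad \Psi(u)=(p-1)\int_k^us^{p-2}\varphi(s)\dd s .
\end{equation}
Now approximate $(s-k)_\pm$ by such functions $\varphi_j$, with
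$\varphi_j(k)=0$, $|\varphi_j'|\le1$ and
$\varphi_j'(s)\to\pm\un_{\{\pm(s-k)>0\}}$ for $s>0$. Since $\nabla_vu=0$ almost
everywhere on $\{u=0\}$, dominated convergence shows that \eqref{e:chain} holds
for $\varphi(s)=(s-k)_\pm$. In this case $\pm\Psi(u)=k^p\Phi_\pm(w)$. Dividing
by $k^p$ and using \eqref{e:structure}, we obtain
\begin{equation}\label{e:tested}
 -\int\Phi_\pm(w)\,\T\phi+\lambda\int|\nabla_vw|^p\phi
 \le\Lambda\int|\nabla_vw|^{p-1}w\,|\nabla_v\phi| .
\end{equation}

\noindent\textsc{Step 3: the cut-off function.}
We take
\[
 \phi(\tau,x,v)=\eta(\tau)\,\zeta_1\big(x-x_0-(\tau-t_0)v_0\big)\,
 \zeta_2(v-v_0)^p .
\]
Here $\zeta_1$ is the radial, piecewise linear cut-off between $B_{r^{p+1}}$ and
$B_{R^{p+1}}$, and $\zeta_2$ is the one between $B_r$ and $B_R$. On the support
of $\phi$,
\[
 |\nabla\zeta_2|\le\frac1{R-r},\qquad
 |(v-v_0)\cdot\nabla\zeta_1|\le\frac{R}{R^{p+1}-r^{p+1}}\le\frac1{(R-r)^p}.
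\]
By Young's inequality, the right hand side of \eqref{e:tested} is at most
\[
 \frac\lambda2\int|\nabla_vw|^p\phi
 +C(p,\lambda,\Lambda)\int w^p\,\eta\,\zeta_1|\nabla\zeta_2|^p .
\]
We also have $w^p+\Phi_\pm(w)\le C(p)W$. Letting $\eta$ tend to $\un_{(s,t)}$,
we obtain \eqref{e:energy} for almost every $s<t$.
\end{proof}

\begin{remark}\label{r:psmall}
Let $p<2$. The condition $\nabla_v(u^{p-1})\in L^p_{\mathrm{loc}}$ was only used
to prove \eqref{e:conv}. It is automatic if $u$ is locally bounded away from
$0$. It also holds for every $u\in\E^-$: by Lemma~\ref{l:grad}, the set
$\{2^{-j-1}\le u<2^{-j}\}$ contributes at most $C2^{-jp(p-1)}$ to the local
integral of $|\nabla_v(u^{p-1})|^p$. The condition therefore excludes no
solution or super-solution that satisfies the energy inequalities.
\end{remark}

\section{Appendix: the H\"older estimate}\label{a:holder}

\begin{proof}[Proof of Theorem~\ref{t:main}\,{\rm(iv)}]
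The classes $\DG_p^\pm$ are preserved by adding constants, and they are
exchanged by $u\mapsto-u$. Choose an open set $U''$ with
$U\Subset U''\Subset U'$. Applying (i) to $u$ and $-u$ gives
$\sup_{U''}|u|\le C\|u\|_{L^p(U')}$.

Let $\mathcal N=(-1,1)\times B_1\times B_1$ and
$\mathcal N_r(z)=z\circ S_r(\mathcal N)$. The sets
\[
 U_-=(-\tfrac34,-\tfrac12)\times B_{1/8}\times B_{1/8},\qquad
 U_+=S_{1/8}(\mathcal N)
\]
form an admissible pair in $\mathcal N$. Assume that $\mathcal N_r(z)\subset U''$
and let $\tilde u=u(z\circ S_r(\cdot))$. The functions
$\tilde u-\inf_{\mathcal N}\tilde u$ and $\sup_{\mathcal N}\tilde u-\tilde u$ are
non-negative and belong to $\DG_p^-(\mathcal N,\gamma)$. One of them is at least
$\frac12\osc_{\mathcal N}\tilde u$ on half of $U_-$. Applying (ii) to this
function, we get
\[
 \osc_{\mathcal N_{r/8}(z)}u\le(1-c)\osc_{\mathcal N_r(z)}u
\]
with a universal $c\in(0,\frac12)$. Define $\alpha_0$ by $8^{-\alpha_0}=1-c$. By
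iteration,
\[ \osc_{\mathcal N_r(z)}u\le Cr^{\alpha_0}\sup_{U''}|u| \]
for all $z\in\overline U$ and all small $r$. For these $z$ and $r$, the set
$\mathcal N_r(z)$ contains the Euclidean ball of center $z$ and radius
$c'r^{p+1}$, where $c'>0$ depends only on $\Omega$. This proves (iv) with
$\alpha=\alpha_0/(p+1)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{aamn} D.~Albritton, S.~Armstrong, J.-C.~Mourrat and M.~Novack,
\emph{Variational methods for the kinetic Fokker-Planck equation},
Anal. PDE, 17 (2024).

\bibitem{bony} J.-M.~Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack
et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques
d\'eg\'en\'er\'es}, Ann. Inst. Fourier, 19 (1969).

\bibitem{dg} E.~De~Giorgi, \emph{Sulla differenziabilit\`a e l'analiticit\`a
delle estremali degli integrali multipli regolari}, Mem. Accad. Sci. Torino
Cl. Sci. Fis. Mat. Nat. (3), 3 (1957).

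\bibitem{dibenedetto} E.~DiBenedetto, \emph{Harnack estimates in certain
function classes}, Atti Sem. Mat. Fis. Univ. Modena, 37 (1989).

\bibitem{dgv} E.~DiBenedetto, U.~Gianazza and V.~Vespri, \emph{Local clustering
of the non-zero set of functions in $W^{1,1}(E)$}, Rend. Lincei Mat. Appl.,
17 (2006).

\bibitem{dt} E.~DiBenedetto and N.~S.~Trudinger, \emph{Harnack inequalities for
quasi-minima of variational integrals}, Ann. Inst. H.~Poincar\'e Anal. Non
Lin\'eaire, 1 (1984).

\bibitem{dh} H.~Dietert and J.~Hirsch, \emph{Regularity for rough hypoelliptic
equations}, arXiv:2209.08077.

\bibitem{dmnz} H.~Dietert, C.~Mouhot, L.~Niebel and R.~Zacher, \emph{Critical
trajectories in kinetic geometry}, preprint, 2025.

\bibitem{dnz} H.~Dietert, L.~Niebel and R.~Zacher, \emph{Nonlinear kinetic
diffusion equations with $p$-growth}, arXiv:2605.18521.

\bibitem{gn} P.~Garain and K.~Nystr\"om, \emph{On regularity and existence of
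weak solutions to nonlinear Kolmogorov-Fokker-Planck type equations with rough
coefficients}, arXiv:2204.12277.

\bibitem{gv} U.~Gianazza and V.~Vespri, \emph{Parabolic De Giorgi classes of
order $p$ and the Harnack inequality}, Calc. Var. Partial Differential
Equations, 26 (2006).

\bibitem{gimv} F.~Golse, C.~Imbert, C.~Mouhot and A.~F.~Vasseur, \emph{Harnack
inequality for kinetic Fokker-Planck equations with rough coefficients and
application to the Landau equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5),
19 (2019).

\bibitem{guerand} J.~Guerand, \emph{Quantitative regularity for parabolic De
Giorgi classes}, arXiv:1903.07421.

\bibitem{gi} J.~Guerand and C.~Imbert, \emph{Log-transform and the weak Harnack
inequality for kinetic Fokker-Planck equations}, arXiv:2102.04105.

\bibitem{gm} J.~Guerand and C.~Mouhot, \emph{Quantitative De Giorgi methods in
kinetic theory}, J. \'Ec. polytech. Math., 9 (2022).

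\bibitem{hormander} L.~H\"ormander, \emph{Hypoelliptic second order
differential equations}, Acta Math., 119 (1967).

\bibitem{imbert} C.~Imbert, \emph{De Giorgi's regularity theory for elliptic,
parabolic and kinetic equations}, arXiv:2601.15238.

\bibitem{is} C.~Imbert and L.~Silvestre, \emph{The weak Harnack inequality for
the Boltzmann equation without cut-off}, J. Eur. Math. Soc., 22 (2020).

\bibitem{kahane} J.-P.~Kahane, \emph{Trois notes sur les ensembles parfaits
lin\'eaires}, Enseign. Math. (2), 15 (1969).

\bibitem{kk} J.~Kinnunen and T.~Kuusi, \emph{Local behaviour of solutions to
doubly nonlinear parabolic equations}, Math. Ann., 337 (2007).

\bibitem{kruzhkov} S.~N.~Kruzhkov, \emph{A priori bounds for generalized
solutions of second-order elliptic and parabolic equations}, Dokl. Akad. Nauk
SSSR, 150 (1963).

\bibitem{lsu} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva,
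\emph{Linear and quasi-linear equations of parabolic type}, American
Mathematical Society, 1968.

\bibitem{nz} L.~Niebel and R.~Zacher, \emph{On a kinetic Poincar\'e inequality
and beyond}, arXiv:2212.03199.

\bibitem{pp} A.~Pascucci and S.~Polidoro, \emph{The Moser's iterative method
for a class of ultraparabolic equations}, Commun. Contemp. Math., 6 (2004).

\bibitem{trudinger} N.~S.~Trudinger, \emph{Pointwise estimates and quasilinear
parabolic equations}, Comm. Pure Appl. Math., 21 (1968).

\bibitem{wang} G.~L.~Wang, \emph{Harnack inequalities for functions in De
Giorgi parabolic class}, in Partial Differential Equations (Tianjin, 1986),
Lecture Notes in Math. 1306, Springer, 1988.

\bibitem{wz} W.~Wang and L.~Zhang, \emph{The $C^\alpha$ regularity of a class
of non-homogeneous ultraparabolic equations}, Sci. China Ser. A, 52 (2009).

\end{thebibliography}

\end{document}
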